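\documentclass[english]{amsart}
\usepackage{babel,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\pf}{p_\flat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{Normal webs of curves of maximal rank on a threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A web formed by $d$ foliations by curves on a complex threefold has at most
$\binom{d-1}{3}$ independent abelian relations. By Abel's theorem, equality holds for the
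web that a surface of degree $d$ in $\PP^3$ induces on a complex of lines. Such a web is
normal: its tangent directions at each point lie on a conic. We prove the converse for
large $d$: if $d>60$, every normal web of maximal rank comes from a surface of degree $d$.
The same holds for every $d\geq 7$ if the tangent directions have maximal variation in
moduli. The lines on a cubic threefold show that this fails for $d=6$.
\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a germ of a complex manifold of dimension three. A \emph{$d$-web of curves}
$\sW$ on $U$ consists of $d$ foliations by curves $\sF_1,\dots,\sF_d$, any three of which
have independent tangent directions. An \emph{abelian relation} of $\sW$ is an identity
\[
\omega_1+\dots+\omega_d=0,
\]
where $\omega_i$ is the pull-back of a holomorphic $2$-form on the leaf space of $\sF_i$.
The dimension of the space of abelian relations is the \emph{rank} of $\sW$. By a theorem of
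Damiano (\cite{Da83}, see also \cite[Prop.1.1]{Pi22}) it is at most $\binom{d-1}{3}$. We say
that $\sW$ has \emph{maximal rank} if equality holds.

The basic examples come from projective geometry. Let $S\subset\PP^3$ be a reduced surface of
degree $d$, and let $\ell$ be a line that meets it transversally. Let $U\subset\G(1,3)$ be any
germ of a smooth hypersurface through $[\ell]$ such that the homomorphisms of rank one in
$T_{[\ell]}U\subset\Hom(\C^2,\C^2)$ form a cone over a smooth conic. The $d$ intersection
points of a line with $S$ define $d$ submersions $U\to S$, whose fibres form a web. By Abel's
theorem \cite{Gr76} the sections of $\omega_S\simeq\mathcal O_S(d-4)$ have trace zero, so this
web has maximal rank. We call a web \emph{algebraisable} if near a general point it is
isomorphic to a web of this kind.

If we work on the whole Grassmannian instead of a hypersurface, the converse of this
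construction is known.

\begin{theorem}[\cite{PT13}, see also \cite{He04}]
For $d\geq5$, a $d$-web of codimension two on a fourfold that has rank $\binom{d-1}{3}$ is
locally isomorphic to the web defined on $\G(1,3)$ by a surface of degree $d$.
\end{theorem}

On a threefold there is a further necessary condition. The $d$ tangent directions of an
algebraisable web at a point $x$ lie on a conic $C_x$ in the plane of directions at $x$.
Borrowing the term used by Chern and Griffiths in codimension one \cite{CG78,CG81}, we call a
web with this property \emph{normal}. We say that a normal web has \emph{maximal variation} if
the cross-ratios of the $d$ points of $C_x\simeq\PP^1$ include three independent functions of
$x$.

\begin{theorem}\label{maintheorem}
Let $\sW$ be a normal $d$-web of curves of maximal rank on a threefold. Then $\sW$ is
algebraisable in each of the following cases:
\begin{enumerate}
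\item $d>60$;
\item $d\geq7$ and $\sW$ has maximal variation.
\end{enumerate}
\end{theorem}

Normality cannot be omitted for any $d\geq6$, and the bound $d\geq7$ in the second statement
is optimal (cf.\ Proposition \ref{propositionexamples}). We do not expect the bound in the first
statement to be optimal. For $7\leq d\leq60$ we leave open whether the special webs
described in Theorem \ref{theoremdefect} below exist, and we classify neither the normal
$6$-webs nor the non-normal webs of maximal rank.

Theorem \ref{maintheorem} solves, for normal webs of curves of large order in dimension three,
the problem of Chern and Griffiths of determining the webs of maximal rank
(\cite[p.83]{CG81}, see \cite[\S1.1]{Pi22} for webs of curves). The algebraisation theorems
of Bol \cite{BB38}, Chern and Griffiths \cite{CG78,CG81}, Tr\'epreau \cite{Tr05}, and Pirio and
Tr\'epreau \cite{PT13} all concern webs whose codimension divides the dimension of the ambient
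manifold. Much less is known for curves in a threefold. Blaschke and Walberer \cite{BW34}
treated relations among $1$-forms for $3$-webs. Damiano \cite{Da83} and Pirio \cite{Pi22}
studied quadrilateral webs, and Pirio the webs of lines on cubic threefolds. Dufour and Lehmann
\cite{DL22} showed that there are infinitely many non-isomorphic $4$-webs of maximal rank.

\medskip
\begin{center}
{\bf Idea of the proof and structure of the paper.}
\end{center}

The classical method of Poincar\'e and Blaschke attaches to each point of $U$ a rational normal
curve in the dual of the space of abelian relations. One then has to show that these curves
sweep out a variety of small dimension. In \cite{Tr05,PT13} this follows from the existence of
sufficiently many relations with independent $1$-jets. In our situation the differential system
of abelian relations is much less overdetermined, and we work instead with the relations that
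vanish to the highest possible order at a point.

In Section \ref{sectionobjects} we attach to a normal web a binary form of degree $d-6$ on the
conics $C_x$, which we call its \emph{defect}. We show that maximal rank imposes a linear
differential equation of Codazzi type on the tensor product of the defect with the equation of
the $d$ tangent directions. Very few tensor products can satisfy this equation. This leads to
the central result of the paper, proved in Section \ref{sectionproofdefect}.

\begin{theorem}\label{theoremdefect}
Let $\sW$ be a normal $d$-web of maximal rank with $d\geq7$, and suppose that its defect is not
identically zero. Then the following holds near a general point.
\begin{enumerate}
\item Each root of the defect defines a foliation by curves $\sG$ along which the cross-ratios
of $\sW$ are constant. The projection onto the leaf space of $\sG$ maps every $\sF_i\neq\sG$
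onto a foliation of this surface.
\item The defect has at most two distinct roots.
\item If it has two distinct roots, then $d\leq8$. If it has only one, then $d\leq60$.
\end{enumerate}
\end{theorem}

In Section \ref{sectionalgebraisation} we reconstruct the surface $S$ when the defect vanishes,
and deduce Theorem \ref{maintheorem}. The appendix contains the two examples mentioned above.

Some of our tools have well-known counterparts in differential geometry. The flat equation of
Subsection \ref{subsectionflat} is the three-dimensional twistor equation, and the study of a
field equation at a root of a binary form is modelled on the theory of principal null directions
\cite{PR86}. The operator $Z$ below plays the role of the extrinsic invariants of \cite{DMM19}.
We prove what we need about them directly.

\medskip
\begin{center}
{\bf Notation}
\end{center}

All objects are holomorphic. We shrink $U$ and move its base point to a general point whenever
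this is convenient. We assume $d\geq5$ and set $m:=d-4$.

We denote by $V_n$ the space of polynomials of degree at most $n$ in a variable $t$, viewed as
binary forms of degree $n$. The coefficient of $t^j$ in $\varphi$ is $\varphi_j$, and
$\delta_j\in V_n^*$ is the functional $\varphi\mapsto\varphi_j$. A prime denotes $\partial_t$,
and $\theta:=t\partial_t$. The Lie algebra $\mathfrak{sl}_2$ acts on $V_n$ by
\[
L_0=\partial_t,\qquad L_1=\theta-\tfrac n2,\qquad L_2=t(\theta-n),
\]
hence also on duals and tensor products. The map $t^a\mapsto L_a$ identifies $V_2$ with the
adjoint representation. On $V_n^*$ we have
\begin{equation}\label{dualaction}
L_0\delta_j=-(j+1)\delta_{j+1},\quad L_1\delta_j=(\tfrac n2-j)\delta_j,\quad
L_2\delta_j=(n+1-j)\delta_{j-1},
\end{equation}
where $\delta_{-1}=\delta_{n+1}=0$.

An operator $Y\in\Hom(V_m,V_{m+2})$ has \emph{shift} $s$ if $Y(t^j)=y_jt^{j+s}$ for all $j$ and
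some scalars $y_j$. Equivalently $L_1Y=(s-1)Y$. Operators of shift one are called
\emph{diagonal}.

We write $[h]$ for the polynomial part of a rational function $h$ of $t$. We will often use
the following form of Lagrange interpolation. If $P$ has $d$ simple roots $t_i$ and degree $d$,
then $\sum_i a_i\chi(t_i)/P'(t_i)=0$ for all $\chi\in V_k$ if and only if the $a_i$ are the values
at the $t_i$ of an element of $V_{d-2-k}$.

\section{The objects}\label{sectionobjects}

\subsection{The abelian equation and the defect}

Let $\sW$ be a normal $d$-web. The conics $C_x$ are smooth, since no three directions of the
web are collinear. A \emph{conic frame} is a frame $(e_0,e_1,e_2)$ of vector fields such that
\[
p=p(t):=e_0+te_1+t^2e_2
\]
parametrises these conics. The foliation $\sF_i$ is generated by $X_i:=p(t_i)$ for a function
$t_i:U\to\PP^1$. Suppose for the moment that the $t_i$ are finite. Set $P:=\prod(t-t_i)$, and
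choose a polynomial $g$ in $t$ with coefficients holomorphic on $U$ such that
\[
g(t_i)=g_i:=X_i(t_i).
\]
Fix a volume form $v$. An abelian relation can be written $\omega_i=f_i\,\iota_{X_i}v$, where
$\sum f_iX_i=0$ and $\dv(f_iX_i)=0$ for every $i$. The first condition means that
$f_i=\varphi(t_i)/P'(t_i)$ for a map $\varphi:U\to V_m$.

\begin{lemma}\label{lemmaequation}
There is a map $c:U\to V_2$ such that $\varphi$ defines an abelian relation if and only if
\begin{equation}\label{equation}
p\varphi=Z\varphi,
\end{equation}
where $Z:U\to\Hom(V_m,V_{m+2})$ is given by
\begin{equation}\label{formulaZ}
Z\varphi=-(g\varphi)'+\big([gP'/P]+c\big)\varphi+P\,[g\varphi/P]'.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z^\circ$ be the operator \eqref{formulaZ} with $c=0$. Since
\[
Z^\circ\varphi=-P\big(g\varphi/P-[g\varphi/P]\big)'-\big(gP'/P-[gP'/P]\big)\varphi,
\]
the polynomial $Z^\circ\varphi$ has degree at most $d-2=m+2$. From
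$X_i(\varphi(t_i))=(p\varphi)(t_i)+g_i\varphi'(t_i)$ we get
\[
P'(t_i)\dv(f_iX_i)=(p\varphi-Z^\circ\varphi)(t_i)-c_i\varphi(t_i)
\]
with functions $c_i$ that do not depend on $\varphi$. Divide by $P'(t_i)$ and sum over $i$. As
$\sum f_iX_i=0$ and $p\varphi-Z^\circ\varphi$ has degree at most $d-2$, we find
$\sum c_i\varphi(t_i)/P'(t_i)=0$ for all $\varphi\in V_m$. So $c_i=c(t_i)$ with $c\in V_2$. Finally
$p\varphi-Z\varphi$ is zero if and only if it vanishes at all the $t_i$.
\end{proof}

\begin{definition}
The \emph{defect} of $\sW$ is the functional $Q:U\to V_{m-2}^*$ given by
\[
Q(\chi):=\sum_i g_i\,\chi(t_i)/P'(t_i).
\]
We identify it with the binary form $q(s):=Q\big((t-s)^{m-2}\big)$ of degree $d-6$.
\end{definition}

Thus $Q=0$ if and only if $g$ can be chosen of degree at most four. To see that the defect is
intrinsic, consider the $SL_2$-equivariant map
\[
\pi:\Hom(V_m,V_{m+2})\to V_{m-2}^*\otimes V_d,\qquad
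(\pi Z)(\chi)(s):=Z\big((t-s)^2\chi\big)\big|_{t=s}.
\]
It annihilates differential operators of order at most one in $t$. If
$h:=g\chi/P=[h]+h_1t^{-1}+h_2t^{-2}+\dots$, then $h_1=Q(\chi)$ and
$[(t-s)^2h]=(t-s)^2[h]+h_1(t-2s)+h_2$. So \eqref{formulaZ} gives
\begin{equation}\label{formulaN}
N:=\pi Z=Q\otimes P.
\end{equation}

Two conic frames differ by a scalar factor and a M\"obius transformation of $t$, both depending on
$x\in U$. The form $\omega_i$ is the residue at $t_i$ of $(\varphi/P)\,\iota_{p(t)}v\,dt$, so
$\varphi$ and $P$ transform as binary forms, up to scalar factors. The derivatives of the
transition functions change $Z$ by a first order operator in $t$. Therefore $N$ is a tensor, and
the roots of $q$ are well-defined points of $C_x$. This also gives a meaning to \eqref{equation}
and \eqref{formulaN} in frames where some $t_i$ is infinite. For instance, if
$N=\delta_k\otimes z$, then in the frame $\tilde p(t)=\kappa^{-1}p(\mu t)$ we have
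\begin{equation}\label{rescaling}
\tilde N=\delta_k\otimes\tilde z,\qquad \tilde z_j=\kappa^{-1}\mu^{j-k-2}z_j.
\end{equation}

\subsection{The flat equation}\label{subsectionflat}

Let $x_0,x_1,x_2$ be coordinates, and set
\[
\pf:=\partial_0+t\partial_1+t^2\partial_2,\qquad w_1:=x_1-tx_0,\qquad w_2:=x_2-tx_1.
\]
A \emph{flat solution} is a polynomial map $\varphi:\C^3\to V_m$ with $\pf\varphi=0$. A polynomial
in $(x,t)$ annihilated by $\pf$ is determined by its restriction to $x_0=0$, so it is of the form
$f(t,w_1,w_2)$. Its degree in $t$ is the total degree of $f$. Hence the flat solutions are the
polynomials of degree at most $m$ in $t,w_1,w_2$. They form a space of dimension
$\binom{m+3}{3}=\binom{d-1}{3}$, and they have degree at most $m$ in $x$.

Consider now any equation of the form \eqref{equation}, and choose coordinates with
$e_a=\partial_a$ at the origin. The initial term of a formal solution, that is, its homogeneous
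part of lowest degree in $x$, is a flat solution. So there are at most $\binom{m+3}{3}$
independent formal solutions.

\begin{definition}
The equation $p\varphi=Z\varphi$ is \emph{complete} if it has $\binom{m+3}{3}$ independent
holomorphic solutions.
\end{definition}

In this case every homogeneous flat solution is the initial term of a solution, and every
formal solution converges. The equation of a web of maximal rank is complete at every point.

\begin{lemma}\label{lemmamodels}
The equation $\pf\varphi=Z\varphi$ is complete if $Z$ is constant, and also if $Z=x_1\zeta$ with
$\zeta$ constant and diagonal.
\end{lemma}

\begin{proof}
Let $Z$ be constant. Over $\C[\xi_0,\xi_1,\xi_2,h]$ let $M$ be the cokernel of the transpose of
$(\xi_0+t\xi_1+t^2\xi_2)-hZ$, a matrix of size $(m+1)\times(m+3)$. Multiplication by a non-zero
quadratic polynomial is injective, so the support of $M$ meets $h=0$ only at the origin. Hence
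it has the expected codimension three. The Buchsbaum--Rim complex is then a free resolution of
$M$ of length three \cite[Thm.A2.10]{Ei95}, so $M$ is Cohen--Macaulay, hence finite and free over
$\C[h]$. Its fibres at $h=1$ and $h=0$ are dual to the solution spaces of $\pf-Z$ and $\pf$, which
therefore have the same dimension.

Let now $Z=x_1\zeta$ with $\zeta(t^j)=\zeta_jt^{j+1}$. The equation reads
\[
\partial_0\varphi_0=\partial_2\varphi_m=0,\qquad
\partial_1\varphi_j=x_1\zeta_j\varphi_j-\partial_0\varphi_{j+1}-\partial_2\varphi_{j-1}
\quad(0\leq j\leq m).
\]
Take $\varphi_j$ polynomial of degree at most $j$ in $x_0$ and at most $m-j$ in $x_2$. What
remains is a linear ordinary differential equation in $x_1$ on a space of dimension
$\sum(j+1)(m-j+1)=\binom{m+3}{3}$.
\end{proof}

\subsection{The Codazzi equation}

A conic frame defines a holomorphic metric, for which $\sum y_ae_a$ has square $y_1^2-y_0y_2$.
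Let $\Gamma_a=\sum_b\Gamma_a^bL_b$ be the coefficients of its Levi-Civita connection in this
frame, where we identify $\mathfrak{so}_3$ with $\mathfrak{sl}_2$. They vanish at a point if and
only if all the brackets $[e_a,e_b]$ vanish there.

\begin{proposition}\label{propositioncodazzi}
If the equation $p\varphi=Z\varphi$ is complete, then $N=\pi Z$ satisfies
\begin{equation}\label{codazzi}
\sum_{a=0}^2L_a(e_a+\Gamma_a)N=0.
\end{equation}
If moreover $p=\pf$, then $\sum_aL_a\partial_aZ=0$.
\end{proposition}

\begin{proof}
Identify the linear form $x_a$ with $t^a\in V_2$, so that $\pf$ is $SL_2$-equivariant. Set
$\mathcal H:=\Hom(V_m,V_{m+2})$ and define
\[
\curl:V_2\otimes\mathcal H\to\mathcal H,\qquad \sum x_aZ_a\mapsto\sum L_aZ_a.
\]
Let $\sK\subset V_2\otimes\mathcal H$ be the submodule of those $Z^1$ with the following property:
for every flat solution $\varphi$ that is homogeneous of degree $m$, there is a $V_m$-valued
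polynomial $\psi$, homogeneous of degree $m+2$, with $\pf\psi=Z^1\varphi$.

\smallskip
{\it Step 1. If the equation is complete and $e_a=\partial_a+O(|x|^3)$, the linear Taylor term
$Z^1$ of $Z$ lies in $\sK$.}
Let $\Phi$ be the solution with initial term $\varphi$. By Lemma \ref{lemmamodels} the equation
$\pf\Phi^0=Z(0)\Phi^0$ also has a solution with initial term $\varphi$. The difference
$\Psi:=\Phi-\Phi^0$ is $O(|x|^{m+1})$ and satisfies
\[
(\pf-Z(0))\Psi=Z^1\varphi+O(|x|^{m+2}).
\]
Its term of degree $m+1$ is a flat solution, hence zero. Its term of degree $m+2$ is the required
$\psi$.

\smallskip
{\it Step 2. We have $\sK=\ker(\curl)$.}
The module $\mathcal H$ is the direct sum of the $V_{2k}$ for $1\leq k\leq m+1$, and the summand
$V_{2k}$ is generated by $\partial_t^{k-1}$. The kernel of $\curl$ on $V_2\otimes V_{2k}$ is
$V_{2k+2}\oplus V_{2k-2}$. It is generated by $t\otimes t^k$, since the product and the second
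transvectant of $t$ and $t^k$ are both non-zero. This generator is of the form $x_1\zeta$ with
$\zeta$ diagonal. So $\ker(\curl)\subset\sK$ by Lemma \ref{lemmamodels} and Step 1.

If the inclusion were strict, $\sK$ would contain some $V_2\otimes V_{2k}$, hence
$x_1\partial_t^{k-1}$. Take $\varphi=(w_2-w_1)^m$. Then some $\psi$ as above satisfies
\[
\pf\psi=x_1(x_0-x_1)^{k-1}(w_2-w_1)^{m-k+1}.
\]
Integrate along the line $x(u)=(u,(u-1)t,(u-1)t^2)$, on which $w_2-w_1=t$. We get
\[
\psi(1,0,0;t)-\psi(0,-t,-t^2;t)=-t^{m-k+2}\int_0^1(1-u)\big(u+(1-u)t\big)^{k-1}du.
\]
The first term on the left has degree at most $m$, and the second is divisible by $t^{m+2}$. But
the coefficient of $t^{m+1}$ on the right is $-1/(k+1)$, a contradiction.

\smallskip
{\it Step 3. Conclusion.}
Steps 1 and 2 prove the assertion for $p=\pf$. In general, fix a point and multiply the frame by
a function $1+O(|x|^2)$ such that the Ricci tensor of the new metric vanishes at this point. This
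does not affect the first derivatives of $N$ there. Since the dimension is three, the whole
curvature tensor vanishes at the point. So in normal coordinates the radially parallel frame is
$\partial_a+O(|x|^3)$. Steps 1 and 2 apply in this frame, in which the derivatives of $N$ at the
point are the $(e_a+\Gamma_a)N$. As $\pi$ is equivariant, we obtain \eqref{codazzi}.
\end{proof}

\section{Proof of Theorem \ref{theoremdefect}}\label{sectionproofdefect}

\begin{proof}
Near a general point the roots of $q$ are holomorphic functions of constant multiplicity, and each
of them is either identically equal or nowhere equal to a given $t_i$.

\smallskip
{\it Step 1. The foliation defined by a root.}
Let $\sigma$ be a root of multiplicity $r$. Fix a point, and choose a conic frame whose brackets
vanish at this point and for which $\sigma$ and the $t_i$ are finite. By \eqref{formulaN} and
\eqref{codazzi} we have at this point
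\[
\sum_a\Big((L_ae_aq)(s)\,P(t)+(L_aq)(s)\,(e_aP)(t)+(e_aq)(s)\,(L_aP)(t)+q(s)\,(L_ae_aP)(t)\Big)=0.
\]
Set $t=t_i$ and take the coefficient of $(s-\sigma)^{r-1}$. Only the two middle terms contribute,
and we obtain
\begin{equation}\label{rootrelation}
p(\sigma)\,t_i+p(t_i)\,\sigma=0.
\end{equation}
Thus the derivative of $t_i$ along $p(\sigma)$ is the value at $t_i$ of a quadratic polynomial that
does not depend on $i$. So $p(\sigma)$ annihilates the cross-ratios. Moreover, if $t_i\neq\sigma$,
\[
[p(\sigma),X_i]=\big(p(\sigma)t_i\big)\big(p'(t_i)+p'(\sigma)\big)
=2\big(p(\sigma)t_i\big)\,\frac{X_i-p(\sigma)}{t_i-\sigma}.
\]
Hence $p(\sigma)$ and $X_i$ span an integrable plane field. This proves the first statement.

The cross-ratios are not all constant. Otherwise the $t_i$ would be constant in a suitable conic
frame, and $Q$ would vanish. Since three distinct points of a conic give independent directions,
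the second statement follows. For the same reason, two distinct roots span an integrable plane
field.

\smallskip
{\it Step 2. Two roots: reduction to a flat frame.}
Suppose that $q$ has two distinct roots $\sigma_1,\sigma_2$ and that $d\geq9$, so $m\geq5$. We will
reach a contradiction in Step 3. In a frame where the roots are $0$ and $\infty$, the defect is a
multiple of $\delta_k$ for some $1\leq k\leq m-3$.

Choose coordinates such that $p(\sigma_1)$ and $p(\sigma_2)$ are multiples of $\partial_0$ and
$\partial_2$. The cross-ratios depend only on $x_1$. So we can choose the frame such that the $t_i$
depend only on $x_1$ and $p(t)x_1=(t-\sigma_1)(t-\sigma_2)$. Denoting $\partial_1$ by a dot, we have
\[
Q(\chi)=\tilde Q\big((t-\sigma_1)(t-\sigma_2)\chi\big),\qquad
\tilde Q(\varphi):=\sum_i\dot t_i\,\varphi(t_i)/P'(t_i),
\]
and $\tilde Q\in V_m^*$ depends only on $x_1$.

We claim that $\sigma_1$ and $\sigma_2$ depend only on $x_1$. Let $\gamma:U\to SL_2$ send them to
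$0$ and $\infty$. Then $\gamma\tilde Q=b_0\delta_0+b_1\delta_{k+1}+b_2\delta_m$ with $b_1\neq0$.
Differentiate along $\partial_0$ or $\partial_2$, and write $(\partial\gamma)\gamma^{-1}=\sum\eta_aL_a$.
By \eqref{dualaction},
\[
\eta_0\big(b_0\delta_1+(k+2)b_1\delta_{k+2}\big)=\eta_2\big((m-k)b_1\delta_k+b_2\delta_{m-1}\big).
\]
If $k\geq2$, the coefficient of $\delta_k$ gives $\eta_2=0$. If $k=1$, the coefficient of $\delta_3$
gives $\eta_0=0$, because $m\geq5$. Both brackets are non-zero, so $\eta_0=\eta_2=0$ in either case.
This proves the claim.

After a change of frame depending only on $x_1$ we therefore have $\sigma_1=0$, $\sigma_2=\infty$ and
\[
p=a\partial_0+t(\partial_1+\alpha\partial_0+\beta\partial_2)+t^2b\partial_2,\qquad
N=\delta_k\otimes z,
\]
where the $t_i$ and $z\in V_d$ depend only on $x_1$. By Step 1 we have
$\partial_2(\alpha+a/t_i)=\partial_0(\beta+bt_i)=0$ whenever $t_i\neq0,\infty$. So $\alpha,a$ are
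functions of $(x_0,x_1)$, and $\beta,b$ are functions of $(x_1,x_2)$. Replacing $x_0$ by a function
of $(x_0,x_1)$ and $x_2$ by a function of $(x_1,x_2)$, we may suppose $\alpha=\beta=0$.

Fix constants $c_0,c_2$, and set $\kappa:=a(c_0,x_1)$ and $\mu^2:=a(c_0,x_1)/b(x_1,c_2)$. The
brackets of the frame $\tilde p(t)=\kappa^{-1}p(\mu t)$ vanish along the curve $x_0=c_0$, $x_2=c_2$.
On this curve \eqref{codazzi} reads $L_1\partial_1\tilde N=0$. As $L_1$ acts on $\delta_k\otimes t^j$
by $j-k-3$, formula \eqref{rescaling} shows that $\kappa^{-1}\mu^{j-k-2}z_j$ is constant for
$j\neq k+3$. The binary form $z$ has simple roots, so $z_j\neq0$ for some $j\leq1$ and some
$j\geq d-1$. Hence $\dot\kappa/\kappa$ and $\dot\mu/\mu$ do not depend on $(c_0,c_2)$. It follows that
$a$ and $b$ are products of functions of one variable, so the frame $\tilde p$ consists of commuting
vector fields. Reparametrising each coordinate, we may suppose that $p=\pf$ and that the $t_i$
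depend only on $x_1$.

\smallskip
{\it Step 3. Two roots: the contradiction.}
With $v=dx_0\wedge dx_1\wedge dx_2$ the operator $Z$ depends only on $x_1$. By Proposition
\ref{propositioncodazzi} its derivative $\zeta:=\dot Z$ is diagonal. Write
$\zeta(t^j)=\zeta_jt^{j+1}$.

If $Y(t^j)=y_jt^{j+s}$, then $(\pi Y)(t^j)=(y_{j+2}-2y_{j+1}+y_j)t^{j+s+2}$. Since
$\pi Z=\delta_k\otimes z$, we get
\[
\zeta_j=\zeta_0+\rho j+\lambda\max(j-k-1,0),\qquad \lambda:=\dot z_{k+3},
\]
for some function $\rho$. The other coefficients of $z$ are constant and the $t_i$ are not all
constant, so we may suppose $\lambda\neq0$.

Let $\varepsilon\in\{0,1\}$ be the order of $z$ at $t=0$, and let $Y$ be the component of $Z$ of shift
$\varepsilon-k-2$. This shift is at most $-2$, so $y_0=y_1=0$, and the same formula gives
$y_j=z_\varepsilon\max(j-k-1,0)$. Lemma \ref{lemmasecond} below, applied with $n=k+2$, yields
\[
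0=\sum_{\varepsilon\leq i<j\leq k+2}(\zeta_j-\zeta_i)=\rho\,\frac{l^3-l}{6}+\lambda(l-1),\qquad
l:=k+3-\varepsilon.
\]
So $-\rho=6\lambda/l(l+1)$. The substitution $t\mapsto1/t$, $x_0\leftrightarrow x_2$ replaces $\zeta_j$
by $\zeta_{m-j}$, the integer $k$ by $m-2-k$, and $\rho$ by $-\rho-\lambda$. Hence also
$\rho+\lambda=6\lambda/\tilde l(\tilde l+1)$, where $\tilde l:=m+1-k-\tilde\varepsilon$ and
$\tilde\varepsilon\in\{0,1\}$ is the order of $z$ at infinity. Thus
\[
\frac{6}{l(l+1)}+\frac{6}{\tilde l(\tilde l+1)}=1.
\]
Since $l,\tilde l\geq3$, this forces $l=\tilde l=3$. So $d=l+\tilde l+\varepsilon+\tilde\varepsilon\leq8$,
a contradiction.

\smallskip
{\it Step 4. One root: the derivatives of $N$.}
Suppose now that $q$ has a single root and that $d>60$. Choose a frame in which this root is $0$ and
the $t_i$ are finite. Then $Q$ is a multiple of $\delta_0$, and $N=\delta_0\otimes z$ with $z=Q(1)P$.
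Let $\varepsilon\in\{0,1\}$ be the order of $z$ at $t=0$, and set $\nu:=2-\varepsilon$.

We will use operators $\sum_{k=i}^jt^kR_k(\theta)$, where the $R_k$ are polynomials with coefficients
holomorphic on $U$. We say that such an operator has \emph{range} $[i,j]$ and \emph{indicial
polynomial} $R_i$. Its \emph{order} is the largest degree of the $R_k$.

There is an operator $T$ of order one, range $[-\nu,3]$ and indicial polynomial
$-z_\varepsilon(\theta-\varepsilon)$ such that
\begin{equation}\label{transport}
e_0z+te_1z+t^2e_2z+Tz=0.
\end{equation}
Indeed, suppose $\varepsilon=0$. Since $\sum\chi(t_i)/t_iP'(t_i)=-\chi(0)/P(0)$, we have $g_i=G(t_i)$,
where $G+z_0/t\in V_4$. The Laurent polynomial $pz+Gz'$ vanishes at all the $t_i$, so it equals $Hz$
with $tH\in V_4$, and we take $T=G\partial_t-H$. If $\varepsilon=1$, say $t_1=0$, then $g_1=0$. The form
of $Q$ shows that $g_i=G(t_i)$ for $i\geq2$, where $G\in V_4$ and $G(0)=-z_1$. Hence
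$(p+G\partial_t)(z/t)=Hz/t$ with $H\in V_3$, and we take $T=G\partial_t-G/t-H$.

Next we expand \eqref{codazzi} by means of \eqref{dualaction}. The coefficient of $\delta_2$ gives
$\Gamma_0^0=0$. The coefficient of $\delta_1$ then gives $e_0z=A_0z$, where $A_0$ is a combination of
$1,L_1,L_2$ and so has range $[0,1]$. The coefficient of $\delta_0$ gives
\begin{equation}\label{deltazero}
(\theta-3)e_1z+t(\theta-d)e_2z+Kz=0,
\end{equation}
where $K$ is a combination of $1$, the $L_a$, and the products $L_aL_b$ other than $L_0^2$. So $K$ has
order at most two and range $[-1,2]$. Solving \eqref{transport} and \eqref{deltazero}, we find
$e_1z=A_1z$ and $e_2z=A_2z$ with
\[
(d-2)A_1=(\theta-d-1)t^{-1}(T+A_0)-K,\qquad A_2=-t^{-1}A_1-t^{-2}(T+A_0).
\]
These operators have order two and ranges $[-\nu-1,2]$ and $[-\nu-2,1]$. Up to the common non-zero
factor $-z_\varepsilon/(d-2)$, their indicial polynomials are
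\[
a_1(\theta)=(\theta-\varepsilon)(\theta-d-\nu-2),\qquad a_2(\theta)=(\theta-\varepsilon)(\theta-\nu-4).
\]

\smallskip
{\it Step 5. One root: elimination.}
Write $[e_1,e_2]=\sum c_ae_a$, and let the $e_a$ act on operators through their coefficients. The
polynomial $z$ is annihilated by
\begin{align*}
B_1&:=[A_1,A_2]+e_2(A_1)-e_1(A_2)+\textstyle\sum c_aA_a,\\
B_2&:=[B_1,A_1]+e_1(B_1).
\end{align*}
The operator $B_1$ has order at most three and range $[-2\nu-3,3]$. Up to a non-zero factor its
indicial polynomial is
\[
I(\theta)=a_2(\theta)a_1(\theta-\nu-2)-a_1(\theta)a_2(\theta-\nu-1)=(\theta-\varepsilon)\,b(\theta),
\]
where
\[
b(\theta)=\begin{cases}
-2\theta^2+(29-2d)\theta+3d-84&\text{if }\varepsilon=0,\\
-2\theta^2+(23-d)\theta+d-57&\text{if }\varepsilon=1.
\end{cases}
\]
The operator $B_2$ has order at most four and range $[-3\nu-4,5]$. Up to a non-zero factor its indicial
polynomial is
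\[
a_1(\theta)I(\theta-\nu-1)-I(\theta)a_1(\theta-2\nu-3)=(\theta-\varepsilon)\,\tilde b(\theta),
\]
where $\deg\tilde b\leq3$ and
\[
\tilde b(\theta)\equiv(\theta-d-\nu-2)(\theta-3)\,b(\theta-\nu-1)\pmod{b(\theta)}.
\]
The polynomials $b$ and $\tilde b$ are coprime. Indeed $b(3)$ equals $-3d-15$ or $-2d-6$, and $b$ decreases
on $[3,\infty)$, so neither $3$ nor $d+\nu+2$ is a root of $b$. The discriminant of $b$ is
$4d^2-92d+169$ or $d^2-38d+73$. It exceeds $4(\nu+1)^2$, so the roots of $b$ do not differ by $\nu+1$.

Fix a point of $U$, and consider the five operators
\[
\theta^it^{2\nu+3}B_1\quad(i=0,1,2),\qquad \theta^it^{3\nu+4}B_2\quad(i=0,1).
\]
They are combinations of $1,\theta,\dots,\theta^5$ whose coefficients are polynomials in $t$, of degree at
most $2\nu+6$ for the first three operators and at most $3\nu+9$ for the last two. Let $\Delta(t)$ be the
determinant of the coefficients of $\theta,\dots,\theta^5$. Then $\deg\Delta\leq12\nu+36$. Since $b$ and
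$\tilde b$ are coprime, the five operators reduce at $t=0$ to a basis of the polynomials in $\theta$ of
degree at most five that vanish at $\varepsilon$. So $\Delta(0)\neq0$.

At a non-zero root $t_i$ we have $z=0$ and $\theta z\neq0$. As the five operators annihilate $z$, this
implies $\Delta(t_i)=0$. Therefore $d-\varepsilon\leq12\nu+36=60-12\varepsilon$, which contradicts $d>60$.
\end{proof}

\begin{lemma}\label{lemmasecond}
Let $\pf\varphi=Z\varphi$ be a complete equation such that $Z$ depends only on $x_1$ and $\dot Z$ is
diagonal. Write $\dot Z(0)(t^j)=\zeta_jt^{j+1}$. Let $\varepsilon\in\{0,1\}$ and
$\varepsilon+2\leq n\leq m$, and let $Y$ be the component of $Z(0)$ of shift $\varepsilon-n$. If $Y(t^j)=0$
for $j<n$ and $Y(t^n)\neq0$, then
\[
\sum_{\varepsilon\leq i<j\leq n}(\zeta_j-\zeta_i)=0.
\]
\end{lemma}

\begin{proof}
Set $\zeta:=\dot Z(0)$ and $l:=n-\varepsilon+1$. Let $\Phi$ be a solution with initial term
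$\varphi:=t\,w_1^\varepsilon w_2^{m-1-\varepsilon}$. By Lemma \ref{lemmamodels} the equation
$\pf\Phi^0=Z(0)\Phi^0$ has a solution that agrees with $\Phi$ in degree at most $m$. Set $\Psi:=\Phi-\Phi^0$,
and denote homogeneous parts by superscripts. Then
\begin{gather*}
\pf\Phi^{(m)}=Z(0)\varphi,\qquad \pf\Psi^{(m+1)}=x_1\zeta\varphi,\\
\pf\Psi^{(m+2)}=Z(0)\Psi^{(m+1)}+x_1\zeta\Phi^{(m)}+\tfrac12x_1^2\ddot Z(0)\varphi.
\end{gather*}
Give $t$ weight one and $x_a$ weight $a$, so that $\pf$ preserves weights. Let $w$ be the weight of
$\varphi$. There are no flat solutions of degree $m+1$, so $\Psi^{(m+1)}$ has pure weight $w+2$. Let
$\psi$ be the part of $\Phi^{(m)}$ of weight $w+\varepsilon-n$, and $\tilde\psi$ the part of $\Psi^{(m+2)}$ of
weight $w+2+\varepsilon-n$. Introduce a parameter $\tau$ with $\tau^2=0$, and set
$F:=\varphi+\tau\Psi^{(m+1)}$ and $E:=\psi+\tau\tilde\psi$. The term with $\ddot Z(0)$ has weight $w+3$, so the
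equations above give
\[
(\pf-\tau x_1\zeta)F=0,\qquad(\pf-\tau x_1\zeta)E=YF.
\]
Write $D_j:=\partial_1-\tau\zeta_jx_1$ and $Y(t^j)=y_jt^{j+\varepsilon-n}$. Taking the coefficient of $t^j$, we get
\begin{align}
\partial_0F_j+D_{j-1}F_{j-1}+\partial_2F_{j-2}&=0,\label{equationF}\\
\partial_0E_j+D_{j-1}E_{j-1}+\partial_2E_{j-2}&=y_{j+n-\varepsilon}F_{j+n-\varepsilon},\label{equationE}
\end{align}
where $F_j=E_j=0$ for $j\notin[0,m]$. By descending induction on $j$, the operator $\partial_2^{m+1-j}$
annihilates $F_j$ and $E_j$.

Set $u:=\partial_0^\varepsilon\partial_2^{m-n}F_n$. Modulo $\tau$ it is a non-zero multiple of $x_1^{l-2}$. Its
coefficient of $\tau$ does not involve $x_2$ and has degree and weight $l$, so it is a multiple of $x_1^l$. Thus
$u$ depends only on $x_1$.

By \eqref{equationF} the functions $u_j:=\partial_0^\varepsilon\partial_2^{m-j}F_j$ satisfy $u_{j-1}=-D_ju_j$. We
have $u_n=u$, and $u_{\varepsilon-1}=0$ because $F_{-1}=\partial_0F_0=0$. Hence
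\[
D_\varepsilon D_{\varepsilon+1}\cdots D_nu=0.
\]
By \eqref{equationE} the functions $v_j:=\partial_0^{j+1}\partial_2^{m-n}E_j$ satisfy
\[
v_j+D_{j-1}v_{j-1}+\partial_0\partial_2v_{j-2}=
\begin{cases}y_nu&\text{if }j=\varepsilon,\\0&\text{otherwise.}\end{cases}
\]
So $v_j=0$ for $j<\varepsilon$, then $v_\varepsilon=y_nu$, and $v_{j+1}=-D_jv_j$ for $\varepsilon\leq j\leq n$. Since
$v_{n+1}=0$ and $y_n\neq0$, we obtain
\[
D_n\cdots D_{\varepsilon+1}D_\varepsilon u=0.
\]
Finally $[D_j,D_i]=\tau(\zeta_j-\zeta_i)$. So the difference of the two products is
$\tau\sum_{i<j}(\zeta_j-\zeta_i)\,\partial_1^{l-2}$. As it annihilates $u$, the sum is zero.
\end{proof}

\section{The algebraisation argument}\label{sectionalgebraisation}

\subsection{Technical setup}

In this subsection $\sW$ is a normal web of maximal rank whose defect vanishes identically. We choose a
frame in which the $t_i$ are finite, and take $g\in V_4$. Then $[g\varphi/P]$ does not depend on $t$, so
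\eqref{formulaZ} becomes $Z=-g\partial_t+H$ with $H\in V_3$. The coefficient of $t^3$ in $H$ is $m$ times the
coefficient of $t^4$ in $g$. Consider the vector field
\[
\sX:=p+g\partial_t
\]
on $U\times\C$, and for every $n\geq1$ the equation
\begin{equation}\tag{$E_n$}
\sX\varphi=\tfrac nmH\varphi,\qquad\varphi:U\to V_n.
\end{equation}
The operator $-g\partial_t+\frac nmH$ maps $V_n$ to $V_{n+2}$. So $(E_n)$ is of the form \eqref{equation} with $n$
in place of $m$, and has at most $\binom{n+3}{3}$ independent solutions. The product of a solution of $(E_n)$ and
a solution of $(E_k)$ is a solution of $(E_{n+k})$. By hypothesis $(E_m)$ is complete, and we want to extract
$m$-th roots of its solutions.

\begin{lemma}\label{lemmadivision}
Let $r:\C^3\to V_m$ be a homogeneous polynomial of degree at least $m+1$. If $w_1^{m-1}$ divides $\pf r$, then it
divides $r$.
\end{lemma}

\begin{proof}
Otherwise $r=w_1^j\tilde r$ with $j<m-1$ and $\tilde r$ not divisible by $w_1$. The polynomial $\tilde r$ has degree
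at most $m-j$ in $t$, it is homogeneous of some degree $k>m-j$ in $x$, and $w_1$ divides $\pf\tilde r$. So on the
hypersurface $w_1=0$ it is constant along $\pf$, and it equals $h(t)w_2^k$ for a non-zero polynomial $h$. Evaluating at
$x=(1/t,1,0)$ gives $\tilde r(1/t,1,0;t)=h(t)(-t)^k$. The left hand side is $O(t^{m-j})$ as $t\to\infty$, a
contradiction.
\end{proof}

\begin{lemma}\label{lemmaroot}
The equation $(E_1)$ has four solutions $\psi^0,\psi^1,\psi^2,\psi^3$ with initial terms $1,t,w_1,w_2$.
\end{lemma}

\begin{proof}
Set $D:=\sX-H/m$, and let $f$ be one of $1,t,w_1,w_2$. The multiplication $V_2\otimes V_1\to V_3$ is surjective, so there
is a $V_1$-valued polynomial $\psi$ with initial term $f$ such that $D\psi=O(|x|)$. We improve $\psi$ by induction.
Suppose that $D\psi=e+O(|x|^n)$, where $n\geq2$ and $e$ is homogeneous of degree $n-1$.

Consider first $f=w_1$. Then
\[
(\sX-H)(\psi)^m=m\,w_1^{m-1}e+O(|x|^{m+n-1}),
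\]
and the right hand side vanishes to order $m+n-2$. Since $(E_m)$ is complete, we can remove the terms of $(\psi)^m$ of
degree at most $m+n-2$ one after the other by subtracting solutions. The next term $r$ has degree $m+n-1$ and satisfies
$\pf r=m\,w_1^{m-1}e$. By Lemma \ref{lemmadivision} we have $r=m\,w_1^{m-1}\eta$, where $\eta$ is $V_1$-valued of degree $n$
and $\pf\eta=e$. So $D(\psi-\eta)=O(|x|^n)$. In the limit we get a formal solution $\psi^2$ with initial term $w_1$.

For the other values of $f$ we repeat the argument with $(\psi^2)^{m-1}\psi$ in place of $(\psi)^m$. The products
$(\psi^2)^{m-1}\psi^a$ are formal solutions of $(E_m)$, so they converge. A formal series that is an $m$-th root or a
quotient of convergent series is convergent, so all the $\psi^a$ converge.
\end{proof}

\begin{proposition}\label{propositionalgebraisation}
A normal $d$-web of maximal rank whose defect vanishes identically is algebraisable.
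\end{proposition}

\begin{proof}
We take divergences with respect to $dt\wedge v$. The hypersurfaces $t=t_i$ are invariant under $\sX$, so $\sX P=H_PP$
with $H_P\in V_3$. For a solution $\varphi$ of $(E_m)$ we have
\[
\dv\Big(\frac\varphi P\,\sX\Big)=\frac\varphi P\,(H-H_P+\dv\sX).
\]
The residue of the left hand side at $t=t_i$ is $\dv(f_iX_i)=0$. The value of $\varphi$ at a given point of $U$ is
arbitrary, so the cubic $H-H_P+\dv\sX$ vanishes at all the $t_i$. Hence
\begin{equation}\label{equationP}
\sX P=(H+\dv\sX)P.
\end{equation}

Let $\psi=(\psi^0,\dots,\psi^3):U\times\C\to\C^4$ be given by Lemma \ref{lemmaroot}. Let $\varpi$ be the pull-back under
$\psi$ of the contraction of the standard volume form of $\C^4$ with the Euler vector field. Since $\sX\psi=(H/m)\psi$, we have
$\iota_\sX\varpi=0$, and the Lie derivative of $\varpi$ along $\sX$ is $(4H/m)\varpi$. Therefore
$\varpi=J\,\iota_\sX(dt\wedge v)$ for a function $J$ with
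\begin{equation}\label{equationJ}
\sX J=(4H/m-\dv\sX)J.
\end{equation}
The determinants $\varpi(\partial_t,e_a,e_b)=\det(\psi,\psi',e_a\psi,e_b\psi)$ have degree at most two in $t$. For $(a,b)=(1,2)$
and $(0,1)$ they equal $J$ and $t^2J$, up to an invertible function on $U$. So $J$ does not depend on $t$. The initial terms of
the $\psi^a$ show that $J(0)\neq0$.

By \eqref{equationP} and \eqref{equationJ} the polynomial $JP$ is a solution of $(E_d)$. The $\binom{d+3}{3}$ monomials of degree
$d$ in the $\psi^a$ are solutions of $(E_d)$ with independent initial terms, so they form a basis of its solution space. Thus
there is a form $F$ of degree $d$ such that
\[
JP=F(\psi^0,\psi^1,\psi^2,\psi^3).
\]
Let $S\subset\PP^3$ be the surface $F=0$, and let $\ell_x$ be the line parametrised by $t\mapsto\psi(x,t)$. The differential of
$x\mapsto[\ell_x]$ at the origin is $x\mapsto(w_1,w_2)$. So this map embeds $U$ as a hypersurface in $\G(1,3)$, and the
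homomorphisms of rank one in its tangent space form the cone $x_1^2=x_0x_2$. The line $\ell_x$ meets $S$ in the $d$ distinct points
$[\psi(x,t_i(x))]$. The map $U\to S$ given by the $i$-th point has rank two, again by the form of the initial terms. It is constant
along $\sF_i$ because $\sX$ is tangent to $t=t_i$ and $\sX\psi$ is proportional to $\psi$. Hence $\sW$ is the web induced on $U$
by $S$.
\end{proof}

\subsection{Proof of Theorem \ref{maintheorem}}

Let $\sW$ be a normal web of maximal rank with $d\geq7$. If its defect is not identically zero, it is a binary form of positive
degree, so it has a root. By Theorem \ref{theoremdefect} we then have $d\leq60$, and the cross-ratios are constant along a foliation
by curves, so $\sW$ does not have maximal variation. Thus in both cases of the theorem the defect vanishes, and
Proposition \ref{propositionalgebraisation} applies. \qed

\section{Appendix: two webs that are not algebraisable}

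Both webs below are classical, cf.\ \cite{Da83,Pi22}. We check the properties that show the need for our hypotheses.

\begin{proposition}\label{propositionexamples}
\begin{enumerate}
\item For $d\geq6$, the web of lines through $d$ general points of $\PP^3$ has maximal rank and is not normal.
\item The $6$-web of lines on a general cubic threefold is normal, has maximal rank and maximal variation, and is not
algebraisable.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Seen from a general point, the $d$ points $o_1,\dots,o_d$ give $d$ general points of a plane, so the web is not normal. If we take
four of the $o_i$ as coordinate points, the four forms $d\log(y_a/y_c)\wedge d\log(y_b/y_c)$ with $a<b<c$ have alternating sum zero. This
is an abelian relation. Among the $\binom{d-1}{3}$ relations obtained from the quadruples $\{o_1,o_i,o_j,o_k\}$, exactly one has a pole
along the plane spanned by $o_i,o_j,o_k$. So they are independent.

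(2) Let $X\subset\PP^4$ be the cubic. Its Fano surface $F(X)$ is smooth and irreducible, it has geometric genus ten, and its canonical map
is the Pl\"ucker embedding, of degree $45$ \cite{ClG72}. The six lines through a general point of $X$ lie on the conic defined by the second
fundamental form, so they form a normal web. The trace on $X$ of a holomorphic $2$-form on $F(X)$ is holomorphic, hence zero. So the rank
is ten.

The first components of a basis of abelian relations define a map $U\dashrightarrow\PP^9$, whose image is a projective invariant of the web.
Here it is an open subset of $F(X)$. For an algebraisable $6$-web it lies in the second Veronese image of a sextic surface, which has degree
$24$. So our web is not algebraisable.

Maximal variation is an open condition, so it suffices to give one example. In affine coordinates $(y,z)\in\C^3\times\C$ consider the cubic
$z=\kappa(y)+f_3(y)+c\,zf_2(y)$, where $\kappa$ is a non-degenerate quadratic form, $f_j$ is a form of degree $j$, and $c\in\C$. Near the origin it
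is the graph of
\[
z=\kappa+f_3+c\,\kappa f_2+O(|y|^5).
\]
The directions of the lines through the point over $y$ are the common zeros of the quadratic and cubic Taylor terms at $y$. Restrict forms to
the conic $\kappa=0$, and choose $f_3=1+t^6$ and $f_2=t^2$. The differential at the origin of the map to the moduli space of six points has the
form $A+cB$. Here $B$ sends a tangent vector $\xi$ to the class of $(\partial_\xi\kappa)f_2$ in
\[
V_6/\mathfrak{gl}_2\cdot f_3=V_6/\langle1,t,t^5,t^6\rangle.
\]
So $B$ is bijective, and $A+cB$ is bijective for general $c$.
\end{proof}

\end{document}
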